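\documentclass[12pt]{article}

\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\CH}{\mathbf{CH}^2}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ee}{\varepsilon}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Lie}{\operatorname{Lie}}

\title{Intermediate Jacobians of rationally connected threefolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction.}

Throughout, $X$ is a smooth projective geometrically connected threefold over a
field $k$ of characteristic $p \geq 0$, and $k$ is algebraically closed unless
stated otherwise. We study whether the one-cycles on a rationally connected $X$
are parameterized by a principally polarized abelian variety, and whether this
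variety represents a functor.

Over $\mathbb{C}$ the intermediate Jacobian of such an $X$ is principally
polarized, by Poincar\'e duality and the Hodge--Riemann relations. In arbitrary
characteristic its substitute is Murre's abelian variety $A = Ab^2(X)$. When $X$
is rationally chain connected, $A(k)$ is the group of algebraically trivial
one-cycles modulo rational equivalence, and $T_\ell A$ is $H^3(X, \ZZ_\ell(2))$
modulo torsion for $\ell \neq p$. Benoist and Wittenberg asked whether the cup
product still comes from a principal polarization of $A$ when $p > 0$; see
Property 2.4 and the comment after Proposition 2.5 in \cite{BW1}, and Question
13.4 in \cite{ACV}. We show that the answer is negative in general, and positive
when $X$ is separably rationally connected.

\begin{theorem}\label{pol}
Let $X$ be rationally chain connected. There is a polarization
$\Theta: A \to A^\vee$ whose Weil pairing is, up to sign, the cup product on
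$H^3(X, \ZZ_\ell(2))$ for every $\ell \neq p$.
\begin{enumerate}
\item[(a)] If $X$ is separably rationally connected, then $\Theta$ is principal.
\item[(b)] Let $p > 0$ and $m \geq 5$, and suppose that some power of $p$ is
congruent to $-1$ modulo $m$. Then the Fermat threefold of degree $m$ in
$\mathbb{P}^4$ is rationally chain connected, and its polarization $\Theta$ is
not principal.
\end{enumerate}
\end{theorem}

Murre's variety is characterized by families with smooth base, so it has no
evident functor of points. In \cite{BW2} Benoist and Wittenberg define an
analogue $\CH_{X/k}$ of the Picard functor by sheafifying a part of
$K_0(X \times S)$. They prove that it is representable when $X$ is geometrically
rational, by comparing $X$ with a blow-up of $\mathbb{P}^3$. We remove the
rationality assumption.

\begin{theorem}\label{rep}
Let $k$ be any field and let $X_{\bar k}$ be separably rationally connected.
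Then $\CH_{X/k}$ is represented by a smooth group scheme over $k$. Its identity
component is an abelian variety which becomes $Ab^2(X_{\bar k})$ over $\bar k$,
and $\Theta$ descends to a principal polarization of it.
\end{theorem}

In characteristic zero this covers all rationally connected threefolds, and in
particular all smooth Fano threefolds. To our knowledge the representability is
new even over $\mathbb{C}$.

Both statements are infinitesimal in nature. Connected subgroups of
$\ker \Theta$ are invisible to $\ell$-adic cohomology, and $K_0(X \times S)$ is
hard to compute when $S$ has nilpotents. We use two tools to handle this. First,
a one-cycle $\alpha$ over any base $S$ defines a multiplicative functor
$$
\beta \mapsto \det R\pi_*(\alpha \otimes \beta)
$$
from the Picard groupoid of virtual bundles to line bundles. For algebraically
trivial $\alpha$ this functor kills all automorphisms, and so it descends to a
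line bundle on $S \times A$. Second, after attaching very free rational curves,
every one-cycle over $S$ is locally induced from a smooth base. Over the dual
numbers this shows that the infinitesimal Abel--Jacobi maps of honest families
span $H^2(X, \Omega^1)$.

\bigskip
\noindent
Here is the plan. Section 2 fixes the definitions, proves a rigidity lemma and
produces a family of cycles whose base is smooth over $A$. In Section 3 we
construct $\Theta$ by descent and prove that it is a polarization. Section 4
contains the deformation theory. In Section 5 we study the kernel of $\Theta$
and finish the proof of Theorem \ref{pol}. Theorem \ref{rep} is deduced in
Section 6.

\bigskip
\noindent
The closest earlier results are the following. Benoist and Wittenberg
\cite{BW1} obtained the principal polarization for $p = 0$ and for rational $X$.
Achter, Casalaina-Martin and Vial \cite{ACV} constructed $\Theta$ for all
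rationally chain connected $X$ as a purely inseparable symmetric isogeny. They
proved that it is an isomorphism if $X$ is stably rational, and a polarization
if $X$ lifts suitably to characteristic zero. For conic bundles and cubic
threefolds, principal polarizations come from the theory of Prym varieties; see
Beauville \cite{Be} and, in characteristic two, Ciurca \cite{Ci}. We construct
$\Theta$ again because we need its behavior over nonreduced bases.

Several techniques are borrowed. The determinant functor on virtual bundles is
Deligne's \cite{De1}, and its descent is a version of Bloch's biextension
\cite{Bl}. Baranovsky \cite{Ba} treats second Chern classes and cycles on
surfaces as multiplicative functors, and passes from one to the other by the
dual Buchsbaum--Rim complex; we use both devices in dimension three. Combs were
used to move cycles into smooth parameter spaces by Voisin \cite{Vo} and by
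Koll\'ar and Tian \cite{KT}. The description of tangent vectors to Chow groups
through $K_2$ goes back to van der Kallen \cite{vdK} and Bloch, cf.\ \cite{GG}.

Some questions are left open:
\begin{itemize}
\item The question in \cite{BW1} makes sense whenever $CH_0(X)_{\mathbb{Q}}$ is
supported on a point. Our proof of positivity also uses that $X$ is uniruled.
\item Outside the separably rationally connected case we give examples, but no
criterion for $\Theta$ to be principal.
\item The threefold is defined over a field. We do not treat families of
threefolds.
\end{itemize}

Except in Section 6.2, all base schemes $S, T, U$ are quasi-projective over $k$,
and $X_S = X \times S$. The word ``locally'' refers to the fppf topology unless
another one is named.

\section{Families of one-cycles}

From now on $X$ is rationally chain connected.

\subsection{Definitions.}

Let $A^2(X) \subset CH^2(X)$ be the subgroup of algebraically trivial classes. A
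homomorphism from $A^2(X)$ to the points of an abelian variety is
\textit{regular} if, for every smooth connected pointed variety $(S, s_0)$ and
every $Z \in CH^2(X_S)$, the image of $Z_s - Z_{s_0}$ is given by a morphism
from $S$. There is an initial regular homomorphism $\phi: A^2(X) \to A(k)$, see
\cite{Mu}, \cite{Ka}. By Proposition 2.3 of \cite{BW1}, $\phi$ is bijective, and
Bloch's map on torsion cycles, which commutes with correspondences, induces
\begin{equation}\label{tate}
T_\ell A \simeq H^3(X, \ZZ_\ell(2))/\textrm{torsion}, \qquad \ell \neq p.
\end{equation}

Let $K^\circ(S) \subset K_0(X_S)$ be the group of classes with rank zero,
trivial determinant, and Euler characteristic zero on each fiber over $S$. We
denote by $\CH_{X/k}$ the associated fppf sheaf. In Definition 2.9 of
\cite{BW2} one omits the last condition and divides by the class of a point.
The Euler characteristic splits off that class, so the two definitions agree.

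For smooth $S$, the classes with trivial rank and determinant form the step
$F^2$ of the filtration of $K_0(X_S)$ by codimension, and
$Z(\alpha) := -c_2(\alpha)$ identifies $F^2/F^3$ with $CH^2(X_S)$
(\cite{Fu}, Examples 15.1.5 and 15.3.6). Hence every class in $CH^2(X_S)$ has
the form $Z(\alpha)$ with $\alpha \in K^\circ(S)$. For an algebraically closed
field $\mathbb{K} \supset k$ we have $CH_0(X_{\mathbb{K}}) = \ZZ$, and therefore
\begin{equation}\label{points}
K^\circ(\Spec \mathbb{K}) \simeq CH^2(X_{\mathbb{K}}).
\end{equation}

\medskip
\noindent
\textbf{Definition.} A \textit{family} is a pair $(S, \alpha)$, where $S$ is
\textit{smooth}, $\alpha \in K^\circ(S)$, and $\alpha_s \in A^2(X)$ for all
$s \in S(k)$. It defines a morphism $\psi_\alpha: S \to A$,
$s \mapsto \phi(\alpha_s)$. A \textit{curve family} is a family $(C, \xi)$ whose
base is a smooth projective curve, possibly disconnected.

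\medskip
\noindent
A class over a smooth connected base becomes a family once we subtract one of
its fibers. A cycle over an open curve extends over its smooth compactification.
For a curve family we write $J$ for the Jacobian of $C$, $j: J \to A$ for the
homomorphism induced by $\psi_\xi$, and $Z$ for the correspondence $Z(\xi)$.

\subsection{Rigidity.}

The first step of the next proof is the rigidity argument of Suslin and Lecomte
\cite{Le}. The second is Quillen's trick, in the form given by Ojanguren and
Panin \cite{OP}.

\begin{lemma}\label{rigid}
Let $S$ be smooth and $\alpha \in K^\circ(S)$. If $\alpha_s = 0$ for all
$s \in S(k)$, then $\alpha$ vanishes locally on $S$.
\end{lemma}
\textit{Proof.} We may assume that $S$ is affine and connected, of dimension
$d \geq 1$.

\textit{Step 1: the generic point.} By the decomposition of the diagonal
\cite{BS}, there are $n > 0$, a point $x \in X$ and a smooth projective surface
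$D$ mapping to $X$, such that $n\Delta_X - n(x \times X)$ is pushed forward from
$X \times D$. So $n Z(\alpha)$ is the push-forward of a divisor class on
$D \times S$, obtained from $Z(\alpha)$ by a correspondence. This divisor class
is trivial on all closed fibers. By the seesaw theorem $n Z(\alpha)$ vanishes
over a dense open $S_0 \subset S$.

Let $\mathbb{K}$ be an algebraic closure of $k(S)$. Choose a smooth connected
curve $B$ over $\mathbb{K}$, mapping to $S_0$, whose image passes through the
generic point and through a $k$-point. Extending the cycle over the
compactification $\bar B$, we get a homomorphism
$\Pic^0(\bar B) \to CH^2(X_{\mathbb{K}})$. It is killed by $n$, since its source
is generated by differences of points of $B$. The source is divisible, so the
homomorphism is zero. By \eqref{points}, $\alpha$ vanishes over $\mathbb{K}$,
hence over a finite extension of $k(S)$.

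If $p>0$, a power of Frobenius is a finite flat covering of $S$ by a smooth
scheme. After passing to such a covering we may assume that $\alpha$ vanishes on
a nonempty \'etale $S$-scheme $U$.

\textit{Step 2: the other points.} Let $R$ be the henselization of $S$ at
$s \in S(k)$. We show that $\alpha$ vanishes over $R$. Let $Y \subset S$ be the
complement of the image of $U$. A general linear projection gives a finite map
$(q, t): S \to \mathbb{A}^{d-1} \times \mathbb{A}^1$, with $q$ smooth at $s$ and
finite on $Y$. Put $\Gamma = S \times_{\mathbb{A}^{d-1}} \Spec R$. Then
$t: \Gamma \to \mathbb{A}^1_R$ is finite and flat, the tautological section
$\delta$ is a Cartier divisor in $\Gamma$, and the preimage $Y_R$ of $Y$ is
finite over $R$.

Let $\Sigma$ be the finite set of closed points of $\delta \cup Y_R$. Choose a
function $g \in I_\delta$ which generates $I_\delta$ at each point of $\Sigma$
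and does not take the value $1$ there. Choose a monic polynomial $Q$ over $R$,
of large degree, with $Q(t) \in I_\delta^2 I_{Y_R}$, and put $f = g + Q(t)$.
Substituting $g = f - Q(t)$ into an integral equation for $g$ over $R[t]$ shows
that $t$ is integral over $R[f]$. Hence $f: \Gamma \to \mathbb{A}^1_R$ is
finite. It is flat, since $\Gamma$ is flat over $R$ and its fibers are
Cohen--Macaulay curves. By construction
$$
f^{-1}(0) = \delta \sqcup D_0, \qquad f^{-1}(1) = D_1,
$$
where $D_0$ and $D_1$ avoid $\Sigma$, and therefore avoid $Y_R$.

Each $D_i$ is a finite union of strictly henselian local schemes, so the map
$D_i \to S$ lifts to $U$, and $\alpha$ vanishes on $D_i$. Since $R$ is regular,
the class $f_*\alpha \in K_0(X \times \mathbb{A}^1_R)$ has the same restriction
to $0$ and to $1$. This gives $\alpha|_\delta = 0$. $\square$

\subsection{A smooth covering of Murre's variety.}

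\begin{lemma}\label{cover}
There is a family $(T, \tau)$ such that $\psi_\tau: T \to A$ is smooth and
surjective. There is also a curve family such that $\Lie J \to \Lie A$ is
surjective.
\end{lemma}
\textit{Proof.} Let $\mathfrak{v} \subset \Lie A$ be spanned by the images of
the differentials of all the maps $\psi_\alpha$ at all closed points, translated
to the origin. We claim that $\mathfrak{v} = \Lie A$.

Among the connected families whose image contains $0$, take one whose image has
the largest dimension. Adding another such family does not enlarge the closure
of the image. As $\phi$ is surjective, the chosen family is dominant. For
$p = 0$ the claim follows by generic smoothness.

Let $p > 0$. The annihilator of $\mathfrak{v}$ consists of the invariant
$1$-forms killed by all $\psi_\alpha^*$, so it is stable under the Cartier
operator. Dually, $\mathfrak{v}$ is a restricted Lie subalgebra. It is the Lie
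algebra of a subgroup $G$ of the Frobenius kernel of $A$. Write the resulting
map $A/G \to A^{(p)}$ as $\rho^{(p)}$, where $\rho: A' \to A$ is a purely
inseparable isogeny. For each family, the composition $S \to A \to A/G$ has zero
differential, and so factors through the Frobenius of $S$. This means that
$\psi_\alpha$ lifts to $A'$. Thus $\rho^{-1}\phi$ is regular, and the universal
property of $\phi$ gives a section of $\rho$. Hence $\rho$ is an isomorphism,
$G$ is the whole Frobenius kernel, and $\mathfrak{v} = \Lie A$.

Now a sum of finitely many families, over the product of their bases, is smooth
over $A$ at some point. Restrict it to its smooth locus, and take for $T$ the
disjoint union of finitely many translates by constant cycles. For the second
assertion, take smooth curves through a point of $T$ whose tangent lines span
the tangent space, and compactify them. $\square$

\medskip
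\noindent
We fix $(T, \tau)$ for the rest of the paper.

\section{Cycles as multiplicative functors}

\subsection{Descent of the determinant.}

Let $\mathcal{V}(Y)$ be the Picard groupoid of virtual vector bundles on $Y$,
that is, the fundamental groupoid of the $K$-theory space \cite{De1}. Its
isomorphism classes form $K_0(Y)$, and every object has automorphism group
$K_1(Y)$. We use the same letter for a class and for an object representing it.
For $\alpha \in \mathcal{V}(X_S)$ and $\beta \in \mathcal{V}(X_U)$ set
$$
\langle \alpha, \beta \rangle = \det R\pi_*(\alpha \otimes \beta), \qquad
\pi: X \times S \times U \to S \times U.
$$
This line bundle is functorial in both arguments, commutes with base change, and
takes sums to tensor products.

\begin{lemma}\label{aut}
Suppose that $\alpha$ is the pullback of a family under some morphism. Then, for
any $U$, the automorphisms of $\beta$ act trivially on
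$\langle \alpha, \beta \rangle$.
\end{lemma}
\textit{Proof.} An element $\gamma \in K_1(X_U)$ acts by the unit
$\det \pi_*(\alpha \cdot \gamma)$ on $S \times U$. This unit depends only on the
class of $\alpha$, is multiplicative in it, and commutes with base change. So we
may assume that $(S, \alpha)$ is itself a family. As $S$ is then reduced, it
suffices to restrict to $\{s\} \times U$ for $s \in S(k)$. Write
$\alpha_s = \xi_c - \xi_{c'}$, where $\xi \in K^\circ(C)$ and $C$ is a smooth
connected projective curve. The unit $\det \pi_*(\xi \cdot \gamma)$ on
$C \times U$ is pulled back from $U$, so its values at $c$ and $c'$ agree.
$\square$

\begin{prop}\label{theta}
There is a homomorphism $\Theta: A \to A^\vee$ with the following properties.
\begin{enumerate}
\item[(i)] For families $(S, \alpha)$ and $(U, \beta)$, the pullback of the
Poincar\'e bundle under
$\Theta\psi_\alpha \times \psi_\beta: S \times U \to A^\vee \times A$ is
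$\langle \alpha, \beta \rangle$, up to a line bundle coming from $S$.
\item[(ii)] Let $(S, \alpha)$ be a family and $a: S' \to S$ any morphism. If
$a^*\alpha = 0$ in $K_0(X_{S'})$, then $\Theta \psi_\alpha a = 0$.
\end{enumerate}
\end{prop}
\textit{Proof.} Let $\alpha$ be as in Lemma \ref{aut}, and let
$\beta_1, \beta_2 \in \mathcal{V}(X_U)$ be locally isomorphic. By that lemma,
the local isomorphisms
$\langle \alpha, \beta_1 \rangle \simeq \langle \alpha, \beta_2 \rangle$ do not
depend on any choice, so they glue. The glued isomorphisms are transitive,
compatible with base change, and natural in $\alpha$.

The scheme $T \times_A T$ is smooth. Since $\phi$ is injective, the two
pullbacks of $\tau$ to it agree at all closed points. By Lemma \ref{rigid} they
are locally isomorphic. We obtain a descent datum on
$\langle \alpha, \tau \rangle$, and hence a line bundle $P_\alpha$ on
$S \times A$. It commutes with base change on $S$, and its isomorphism class
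depends only on the class of $\alpha$ in $K_0(X_S)$. Let
$\theta_\alpha: S \to \Pic_{A/k}$ be its classifying map.

The two pullbacks of $\theta_\tau$ to $T \times_A T$ agree at closed points, so
they are equal. Thus $\theta_\tau = \Theta \psi_\tau$ for a morphism
$\Theta: A \to \Pic_{A/k}$. It preserves the origin, and is therefore a
homomorphism to $A^\vee$. For any family $\theta_\alpha = \Theta \psi_\alpha$,
again by comparing closed points. In the situation of (ii) we get
$\Theta \psi_\alpha a = \theta_{a^*\alpha} = 0$.

For (i), apply Lemma \ref{rigid} on the smooth scheme $U \times_A T$. There
$\beta$ and $\tau$ are locally isomorphic. The canonical isomorphism
$\langle \alpha, \beta \rangle \simeq \langle \alpha, \tau \rangle$ descends to
$\langle \alpha, \beta \rangle \simeq (1 \times \psi_\beta)^* P_\alpha$.
$\square$

\bigskip
\noindent
The product of two classes in $F^2$ lies in $F^4$, and its leading term is the
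intersection of the two cycles. So for families the first Chern class of
$\langle \alpha, \beta \rangle$ is $\pi_*(Z(\alpha) \cdot Z(\beta))$. For a
curve family, property (i) therefore gives
\begin{equation}\label{inc}
\psi_\xi^*\, \Theta\, \phi(\gamma) = Z^*\gamma \in \Pic^0(C)
\qquad \textrm{for all } \gamma \in A^2(X).
\end{equation}
The map $\psi_\xi^*: A^\vee \to J$ is the dual $j^\vee$ of $j$. Hence
\begin{equation}\label{h}
h := j^\vee \Theta j: J \to J \quad
\textrm{is induced by the correspondence } Z^* Z_*.
\end{equation}

Choose the curve family so that $j$ is surjective, by Lemma \ref{cover}. Then
\eqref{h} determines $\Theta$ and shows that it is symmetric. Under
\eqref{tate}, the map $T_\ell j$ is the action of $Z_*$ on $H^1(C, \ZZ_\ell(1))$,
up to sign. Since $Z^*$ is adjoint to $Z_*$, the Weil pairing of $\Theta$ is the
cup product, up to a universal sign. By Poincar\'e duality, $\Theta$ is an
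isogeny of degree prime to every $\ell \neq p$. In particular it is an
isomorphism when $p = 0$.

\subsection{Positivity.}

\begin{prop}\label{pos}
The isogeny $\Theta$ is a polarization.
\end{prop}
\textit{Proof.} Let $\mathcal{L}$ be the pullback of the Poincar\'e bundle under
$(\Theta, 1): A \to A^\vee \times A$. Since $\Theta$ is a symmetric isogeny,
$\mathcal{L}$ is nondegenerate, and it suffices to show that it is nef.

Every irreducible curve in $A$ is dominated by a curve in $T$. So, after a
translation, it is the image of a connected curve family $(C, \xi)$ with
$\xi_c = 0$ for some $c \in C$. Both bundles in Proposition \ref{theta}(i) are
then trivial on $C \times \{c\}$, so they are isomorphic. Restricting to the
diagonal gives $\deg \psi_\xi^* \mathcal{L} = Z^2$, computed on $X \times C$.

We use $\mathbb{Q}_\ell$-cohomology and omit Tate twists. For a smooth
projective $Y$, let $E^i(Y)$ be the $\mathbb{Q}$-vector space of algebraic
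classes lying in $H^i(Y) \otimes H^1(C)$. The class of $Z$ is the sum of an
element $z \in E^3(X)$ and an algebraic class in $H^2(X) \otimes H^2(C)$. Thus
$Z^2 = z^2$, and we must prove that $z^2 \geq 0$.

The threefold $X$ is uniruled, so there is a dominant rational map
$\Sigma \times \mathbb{P}^1 \dashrightarrow X$ with $\Sigma$ a smooth projective
surface. Blowing up points and smooth curves $B_i$ resolves it to a generically
finite morphism $f: Y \to X$; see \cite{Ab} or Proposition 4.4 of \cite{CP}. The
space $E^1(Y) = E^1(\Sigma)$ has finite dimension, say $r$.

Let $v \in E^3(Y)$ have zero push-forward in $E^1(\Sigma)$. By the blow-up
formula, $v$ is the orthogonal sum of a class pulled back from
$H^3(\Sigma) \otimes H^1(C)$ and of the Gysin images of classes
$v_i \in E^1(B_i)$. The first summand has square zero. By the Hodge index
theorem on $B_i \times C$,
$$
v^2 = -\sum v_i^2 \geq 0.
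$$
Consequently a negative definite subspace of $E^3(Y)$ has dimension at most $r$.

Let $H$ be the pullback to $Y$ of an ample class on $X$. A nonzero
$b \in E^1(Y)$ corresponds, after scaling, to a nonconstant map $g: Y \to J$.
The restriction of $b$ to (curve)$\,\times\, C$ has square $-2$ times the degree
of $g^*\vartheta$ on the curve, where $\vartheta$ is the theta divisor. Hence
$$
(bH)^2 = -2\, g^*\vartheta \cdot H^2 < 0.
$$
The inequality holds because $g^*\vartheta$ is nef and numerically nonzero,
while $H$ is nef and is the sum of an ample and an effective
$\mathbb{Q}$-divisor. So $H \cdot E^1(Y)$ is negative definite of dimension $r$.

This subspace is orthogonal to $f^*z$. Indeed, $f_* b$ lies in
$H^1(X) \otimes H^1(C)$, which is zero because $X$ has trivial Albanese variety.
By the bound on the dimension, $(f^*z)^2 = \deg f \cdot z^2$ cannot be negative.
$\square$

\section{Combs and first order deformations}

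In this section $X$ is separably rationally connected. Then
$H^0(X, \Omega^i) = 0$ for $i > 0$ (\cite{Ko}, IV.3.8), and by duality
$H^3(X, \OO) = 0$.

\subsection{Reduction to a smooth base.}

\begin{prop}\label{lift}
For any $S$, every $\alpha \in K^\circ(S)$ is, \'etale locally on $S$, the
pullback of a class in $K^\circ(\widetilde S)$ with $\widetilde S$ smooth.
\end{prop}
\textit{Proof.} We work near a point $s \in S(k)$, with $S$ affine, and shrink
$S$ as needed.

\textit{Step 1: a family of smooth curves.} Every vector bundle on $X_S$ is a
quotient of a sum of copies of some $\OO(-n)$. Hence we can write
$\alpha = [E_0] - r[\OO(-n)]$, with $E_0$ a bundle of rank $r \geq 2$ and
$\det E_0 \simeq \OO(-rn)$. Let $E$ be a twist of $E_0$ such that $E_s$ has no
higher cohomology and its sections generate its $1$-jets at every point.

Consider the $1$-jet of a map $\OO^{r-1} \to E_s$ at a fixed point of $X$.
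Having rank at most $r-3$ is a condition of codimension $6$. Having rank $r-2$
without being transverse to that stratum is a condition of codimension $4$. So a
general map drops rank transversally along a smooth curve $D_s$, possibly empty
or disconnected. The map extends over $S$, and its degeneracy scheme $D$ is
smooth and projective over $S$. The dual Buchsbaum--Rim complex
$$
0 \to \OO^{r-1} \to E \to \det E
$$
is a resolution of $\det E|_D$, as in Proposition 1 of \cite{Ba}. Indeed,
locally it is the sum of a split complex and the Koszul complex of two equations
of $D$. Therefore
$$
\alpha = \kappa - [\OO_D(e)]
$$
for some $\kappa \in K_0(X)$ and $e \in \ZZ$.

\textit{Step 2: a comb.} This is the construction of Graber, Harris and Starr
\cite{GHS}. Let $N$ be the normal bundle of $D_s$. Choose distinct points
$x_1, \ldots, x_u \in D_s$ and general lines $L_i \subset N_{x_i}$, so that no
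nonzero section of $N^\vee \otimes \omega_{D_s}$ kills all the $L_i$. By
\cite{Ko}, IV.3.9, II.3.7 and II.3.14, there are disjoint smooth very free
rational curves $B_{i,s}$ such that $B_{i,s}$ meets $D_s$ only at $x_i$, with
normal direction $L_i$.

Let $N'$ be the normal bundle of the nodal curve
$D'_s = D_s \cup \bigcup B_{i,s}$. Its restriction to $D_s$ is the sheaf of
sections of $N$ with simple poles in the directions $L_i$. By Serre duality this
sheaf has no $H^1$. The restriction of $N'$ to $B_{i,s}$ is ample, so it has no
$H^1$ after twisting by $-x_i$. Thus $H^1(N') = 0$, and $D'_s$ lies in the
smooth locus $\mathcal{H}$ of the Hilbert scheme of $X$.

\textit{Step 3: moving the comb.} Let $\mathcal{M}$ be the smooth scheme of very
free embeddings $\mathbb{P}^1 \to X$. Evaluation at $0$ is a smooth map
$\mathcal{M} \to X$. So, over an \'etale neighborhood of $s$, the points $x_i$
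extend to sections $\sigma_i$ of $D$, and the curves $B_{i,s}$ extend to
families $B_i$ through $\sigma_i$, given by maps $S \to \mathcal{M}$. After
shrinking, the $B_i$ are disjoint, and $B_i \cap D = \sigma_i$ as schemes by
Nakayama's lemma. The exact sequence
$$
0 \to \OO_{D'} \to \OO_D \oplus \bigoplus \OO_{B_i} \to
\bigoplus \OO_{\sigma_i} \to 0
$$
shows that the union $D'$ is flat over $S$, with fiber $D'_s$. It also gives
$$
[\OO_D] = [\OO_{D'}] - \sum [\OO_{B_i}] + \sum [\OO_{\sigma_i}].
$$
The right hand side is pulled back from $\mathcal{H} \times \mathcal{M}^u$.
Let $\widetilde S$ be the connected component containing the image of $s$. We
have written $\alpha$ as the pullback of a class $\widetilde\alpha$ over
$\widetilde S$, which differs from $\kappa$ by classes supported in codimension
at least two. Restricting to $s$ shows that the rank, determinant and Euler
characteristic of $\widetilde\alpha$ are trivial. $\square$

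\subsection{Infinitesimal Abel--Jacobi maps.}

Let $p > 0$ and $X[\ee] = X \times \Spec k[\ee]/(\ee^2)$. Taking the coefficient
of $d\ee$ at $\ee = 0$ gives a map $\Omega^2_{X[\ee]/k} \to \Omega^1_X$. For
$\alpha \in K_0(X[\ee])$, let $\delta(\alpha) \in H^2(X, \Omega^1)$ be the image
of the Hodge Chern class $c_2(\alpha) \in H^2(X[\ee], \Omega^2_{X[\ee]/k})$.

\begin{lemma}\label{tangent}
The map $\delta: K^\circ(\Spec k[\ee]) \to H^2(X, \Omega^1)$ is surjective.
\end{lemma}
\textit{Proof.} Let $\mathcal{K}_i$ be the Zariski sheaves of $K$-groups on
$X[\ee]$, and let $w: \mathcal{K}_2 \to \Omega^1_X$ be $\dlog$ followed by the
map above. We first show that $w$ is surjective on $H^2$.

We use the Dennis--Stein symbols $(a, b) \in K_2$, defined when $1 - ab$ is a
unit (\cite{We}, III.5.11). They satisfy $(a, b) = -(b, a)$ and
$$
(a, b) + (a, c) = (a, b + c - abc), \qquad (a, bc) = (ab, c) + (ac, b),
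$$
and $\dlog (a, b) = \pm\, da \wedge db/(1 - ab)$. Let
$\mathcal{R} \subset \mathcal{K}_2$ be generated by the symbols $(a\ee, b\ee)$
with $a, b \in \OO_X$. The relations show that $(a\ee, b\ee) = (ab\ee, \ee)$ and
that $(a\ee, \ee)$ is additive in $a$. So $\mathcal{R}$ is a quotient of
$\OO_X$, and $H^3(X, \mathcal{R}) = 0$. Moreover $w(\mathcal{R}) = 0$.

The symbol $(a\ee, b)$ is additive in $a$ and satisfies the Leibniz rule in $b$.
It is additive in $b$ modulo $\mathcal{R}$, because
$$
(a\ee, b) + (a\ee, c) = (a\ee, b + c - abc\ee) = (a\ee, b + c) + (a\ee, -abc\ee).
$$
As $k$ is perfect, $\Omega^1_{X/\ZZ} = \Omega^1_{X/k}$. Thus
$a\,db \mapsto (a\ee, b)$ defines a map
$\Omega^1_X \to \mathcal{K}_2/\mathcal{R}$, which up to sign is a section of
$w$. It follows that both arrows in
$H^2(\mathcal{K}_2) \to H^2(\mathcal{K}_2/\mathcal{R}) \to H^2(\Omega^1_X)$ are
surjective.

The $K$-theory spaces of the open subsets of $X[\ee]$ form a Zariski sheaf of
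spaces \cite{TT}. Let $\mathbf{K}'$ be its simply connected cover. It maps to
the Eilenberg--MacLane sheaf $K(\mathcal{K}_2, 2)$. The obstructions to lifting
a class $v \in H^2(\mathcal{K}_2)$ to a section of $\mathbf{K}'$ lie in the
groups $H^{i+1}(\mathcal{K}_i)$, $i \geq 3$, which vanish in dimension three. So
$v$ comes from a class $\alpha \in K_0(X[\ee])$ with trivial rank and
determinant.

By Gillet's construction \cite{Gi}, $c_2$ is represented by a map of sheaves of
spaces with target $K(\Omega^2, 2)$, which induces $\pm\dlog$ on $\pi_2$. On
$\mathbf{K}'$ this map factors through $K(\mathcal{K}_2, 2)$. Hence
$\delta(\alpha) = \pm w(v)$. Subtracting a multiple of the class of a constant
point makes the Euler characteristic zero and does not change $\delta(\alpha)$.
$\square$

\begin{prop}\label{span}
If $p > 0$, there is a curve family such that $j$ is surjective and
$Z^*: H^1(X, \Omega^2) \to H^0(C, \Omega^1)$ is injective.
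\end{prop}
\textit{Proof.} Let $y \in H^1(X, \Omega^2)$ be nonzero. By Serre duality and
Lemma \ref{tangent}, $y \cup \delta(\alpha) \neq 0$ for some
$\alpha \in K^\circ(\Spec k[\ee])$. By Proposition \ref{lift}, $\alpha$ is
obtained by restricting a class over a smooth scheme to a tangent vector, which
must be nonzero. Take a smooth curve with this tangent vector, extend the cycle
over its compactification, and subtract a fiber. We obtain a curve family for
which the $1$-form $Z^*y$ takes the value $\pm \int_X y \cup \delta(\alpha)$ on
that vector. So $Z^* y \neq 0$.

Since $H^1(X, \Omega^2)$ is finite dimensional, finitely many such families
detect all of it. Take their disjoint union with the curve family of Lemma
\ref{cover}. $\square$

\section{The degree of the polarization}

The case $p = 0$ of Theorem \ref{pol} is already proved, so let $p > 0$. The
kernel of $\Theta$ is a finite group scheme of $p$-power order, isomorphic to
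its Cartier dual. It is the product of an \'etale part, a multiplicative part
dual to it, and a local-local part.

Let $W = W(k)$, with Frobenius $\sigma$, and put
$M = H^3_{cris}(X/W)/\textrm{torsion}$. The cup product is a perfect pairing on
$M$, and the crystalline Frobenius $\Phi$ satisfies
$\Phi x \cdot \Phi y = p^3 \sigma(x \cdot y)$. For a curve family put
$L = H^1_{cris}(C/W) = H^1_{cris}(J/W)$. The class
$cl(Z) = -c_2(\xi)$ defines adjoint maps $Z^*: M \to L$ and $Z_*: L \to M$, by
pairing $y \in M$ and $l \in L$ to
\begin{equation}\label{triple}
\int_{X \times C} y \cup cl(Z) \cup l.
\end{equation}
They intertwine $\Phi/p$ with the Frobenius of $L$. By \eqref{h},
\begin{equation}\label{hh}
j^* \circ \Theta^* \circ (j^\vee)^* = h^* = \pm Z^* Z_* \quad \textrm{on } L.
\end{equation}
The reduction of $cl(Z)$ modulo $p$ is the de Rham class of $Z$. It comes from
$H^4(X \times C, \Omega^{\geq 2})$ and lifts the Hodge class.

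In Sections 5.1 and 5.2, $X$ is separably rationally connected and the curve
family is that of Proposition \ref{span}.

\subsection{The \'etale part.}

The following lemma is also contained in Theorem 1 of \cite{ACV}. In our setting
it has a short proof.

\begin{lemma}\label{etale}
The kernel of $\Theta$ has no point of order $p$.
\end{lemma}
\textit{Proof.} We recall the following facts from \cite{BK}, \cite{GS},
\cite{GL} and \cite{Gr}. On a smooth variety, the motivic complex $\ZZ/p(i)$ is
the Zariski sheaf $\Omega^i_{\log}$ placed in degree $i$. This sheaf is the
kernel of $1 - \mathrm{Car}$ on closed $i$-forms, where $\mathrm{Car}$ is the
Cartier operator. There are Bockstein maps
$$
H^1(X, \Omega^2_{\log}) \to CH^2(X)[p], \qquad
H^0(C, \Omega^1_{\log}) \to \Pic(C)[p],
$$
the first surjective and the second bijective. They commute with
correspondences, and so do the maps to Hodge cohomology induced by
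$\Omega^i_{\log} \subset \Omega^i$.

The sheaf $\Omega^2/\Omega^2_{\log}$ is an extension of a subsheaf of $\Omega^3$
by a subsheaf of $\Omega^2$, so it has no global sections on $X$. Hence
$H^1(X, \Omega^2_{\log}) \to H^1(X, \Omega^2)$ is injective.

Let $\gamma \in A^2(X)$ satisfy $p\gamma = 0$ and $\Theta\phi(\gamma) = 0$, and
lift it to $\widetilde\gamma \in H^1(X, \Omega^2_{\log})$. By \eqref{inc} we
have $Z^*\gamma = 0$, and so $Z^*\widetilde\gamma = 0$. By Proposition
\ref{span} the image of $\widetilde\gamma$ in $H^1(X, \Omega^2)$ is zero.
Therefore $\widetilde\gamma = 0$ and $\gamma = 0$. $\square$

\subsection{The local-local part.}

Put $F = \Phi/p$ and $V = p^2\Phi^{-1}$ on $M[1/p]$. Then $FV = VF = p$ and
$Fx \cdot y = \sigma(x \cdot Vy)$.

\begin{lemma}\label{nyg}
The lattice $M$ is stable under $F$ and $V$. If $y \in VM$ and $Z^*y \in pL$,
then $y \in pM$.
\end{lemma}
\textit{Proof.} Consider Nygaard's subcomplex \cite{Ny} of the de Rham--Witt
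complex,
$$
\mathcal{N} = (pVW\OO \to VW\Omega^1 \to W\Omega^2 \to W\Omega^3).
$$
Since $\Phi = p^iF$ on $W\Omega^i$, the map $\Phi/p^2$ embeds $\mathcal{N}$ in
$W\Omega^\bullet$, with cokernel
$$
W\Omega^2/FW\Omega^2 \stackrel{d}{\to} W\Omega^3/pFW\Omega^3
$$
in degrees $2$ and $3$. We use the identity
$d^{-1}(pW\Omega^{i+1}) = FW\Omega^i$ and the quasi-isomorphism
$W\Omega^\bullet/p \to \Omega^\bullet$, see \cite{Il}, I.3.21 and I.3.15. They
show that $FW\Omega^3 = W\Omega^3$, that the displayed arrow is injective, and
that its cokernel is $\mathcal{H}^3(\Omega^\bullet) \simeq \Omega^3$. As
$H^0(X, \Omega^3) = 0$, the map
$\Phi/p^2: H^3(X, \mathcal{N}) \to H^3_{cris}(X/W)$ is surjective.

It follows that $VM$ is the image of $H^3(X, \mathcal{N})$ under the map induced
by the inclusion $\mathcal{N} \subset W\Omega^\bullet$. In particular
$VM \subset M$, and by duality $FM \subset M$.

The projection $W\Omega^\bullet \to \Omega^\bullet$ sends $\mathcal{N}$ to
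$\Omega^{\geq 2}$. So $y \in VM$ has a representative $y' \in H^3_{cris}(X/W)$
whose reduction modulo $p$ comes from a class $y'' \in H^3(X, \Omega^{\geq 2})$.
Let $y'''$ be the image of $y''$ in $H^1(X, \Omega^2)$.

Both $y''$ and the de Rham class of $Z$ have Hodge filtration two, and
$X \times C$ has dimension four. Therefore, modulo $p$, the number
\eqref{triple} is the Serre pairing of the form $Z^*y'''$ with the image of $l$
in $H^1(C, \OO)$. The map $L \to H^1(C, \OO)$ is surjective. Thus $Z^*y \in pL$
implies $Z^*y''' = 0$, and $y''' = 0$ by Proposition \ref{span}. Then $y''$
comes from $H^0(X, \Omega^3) = 0$. So $y'$ has zero reduction, and is divisible
by $p$. $\square$

\bigskip
\noindent
\textit{Proof of Theorem \ref{pol}(a).} For a Dieudonn\'e module we denote by a
superscript $0$ the direct summand on which both $F$ and $V$ are topologically
nilpotent. The pairings on $M^0$ and $L^0$ are perfect.

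We claim that $Z^*: M^0/p \to L^0/p$ is injective. Its kernel is stable under
the nilpotent operator $F$. If the kernel were nonzero, it would contain the
class of some $y \notin pM$ with $Fy \in pM$. But $Fy \in pM = FVM$ means that
$y \in VM$, and this contradicts Lemma \ref{nyg}.

Hence $Z^*: M^0 \to L^0$ has torsion free cokernel, and its adjoint
$Z_*: L^0 \to M^0$ is surjective. By \eqref{hh}, the cokernel of $h^*$ on $L^0$
is torsion free. Since $j$ is surjective and $\Theta$ is an isogeny, $j^*$ is
injective and the module
$$
H^1_{cris}(A/W)^0 \big/\, \Theta^* (j^\vee)^* L^0
$$
is torsion. The map $j^*$ embeds it in the cokernel of $h^*$, so it is zero.
Thus $\Theta^*$ is surjective on local-local parts.

The cokernel of $\Theta^*$ is the Dieudonn\'e module of $\ker\Theta$, so
$\ker\Theta$ has no local-local part. By Lemma \ref{etale} it has no \'etale
part, and by duality no multiplicative part. Together with Proposition
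\ref{pos} this shows that $\Theta$ is a principal polarization. $\square$

\subsection{Fermat threefolds.}

\textit{Proof of Theorem \ref{pol}(b).} Let $X$ be given by
$x_0^m + \ldots + x_4^m = 0$. Under our assumption on $m$, Shioda and Katsura
\cite{SK} show that the Fermat surface of degree $m$ is unirational, and that
$X$ is supersingular. By \cite{KM}, the latter means that all slopes of $\Phi$
on $M$ are equal to $3/2$. The sections of $X$ by the hyperplanes $x_4 = tx_3$,
$t^m \neq -1$, are Fermat surfaces. They cover a dense subset of $X$, and all of
them contain the curve $x_3 = x_4 = 0$. So $X$ is rationally chain connected.

Take a curve family with $\Lie J \to \Lie A$ surjective, by Lemma \ref{cover}.
By \eqref{hh}, $H^1_{cris}(A/W)[1/p]$ is a subquotient of $(M[1/p], \Phi/p)$. It
therefore has slope $1/2$, and Frobenius is nilpotent on $H^1_{dR}(A)$. The
kernel of Frobenius there is $H^0(A, \Omega^1)$, on which $j^*$ is injective.
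Hence $j^*$ is injective on $H^1_{dR}(A)$. Dually, $(j^\vee)^*$ is surjective
modulo $p$.

Suppose that $\Theta$ is an isomorphism. Then $h^*$ has rank $2 \dim A$ modulo
$p$. By \eqref{tate} this number is $b_3(X)$, the rank of $M$. So \eqref{hh}
implies that $Z_*: L/p \to M/p$ is surjective.

A smooth hypersurface has torsion free crystalline cohomology, and its Hodge
spectral sequence degenerates \cite{De2}. Thus $M/p = H^3_{dR}(X)$, and this
space contains $H^0(X, \Omega^3)$, which is nonzero since $m \geq 5$. Let
$\omega$ be a nonzero $3$-form. The class $\omega \cup cl(Z)$ has Hodge
filtration five on the fourfold $X \times C$, so it vanishes. Therefore $\omega$
is orthogonal to $Z_*(L/p) = H^3_{dR}(X)$. This contradicts Poincar\'e duality.
$\square$

\bigskip
\noindent
\textbf{Remarks.} (1) The first example is the Fermat quintic for $p = 2$. The
Fermat quintic is an example for every $p$ not congruent to $0$ or $1$ modulo
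$5$, and the Fermat threefold of degree $p^2 + 1$ is one for every $p$.

(2) A homomorphism $A \to A^\vee$ is determined by its Weil pairing. So in case
(b) no principal polarization induces the cup product with either sign, and
Property 2.4 of \cite{BW1} fails. In case (a) that property holds. Indeed, the
universal sign in Section 3.1 must be the one used in \cite{BW1}, as one sees
from their Corollary 2.8 applied to the blow-up of $\mathbb{P}^3$ along an
elliptic curve.

\section{Representability}

We now prove Theorem \ref{rep}. Since $K_0$ commutes with filtered colimits of
rings, so does the sheaf $\CH_{X/k}$. It is therefore determined by its values
on affine schemes of finite type.

\subsection{Algebraically closed fields.}

By Lemma \ref{rigid}, the two pullbacks of $\tau$ to $T \times_A T$ define the
same section of $\CH_{X/k}$. So $\tau$ descends to a morphism of sheaves
$$
u: A \to \CH_{X/k}.
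$$
The same lemma, applied on $S \times_A T$, shows that $\alpha = u\psi_\alpha$
for every family $(S, \alpha)$. Applying this to the sum of the two pullbacks of
$\tau$ to $T \times T$, which covers $A \times A$, we see that $u$ is a
homomorphism.

The map $u$ is injective. Indeed, let $S$ be arbitrary and let $a \in A(S)$
satisfy $u(a) = 0$. After passing to a covering of $S$, the map $a$ lifts to
$a': S \to T$, and $a'^*\tau = 0$ in $K_0(X_S)$. Proposition \ref{theta}(ii)
gives $\Theta a = 0$. By Theorem \ref{pol}(a), $a = 0$.

Choose representatives $\gamma_i$ for the cosets of $A^2(X)$ in $CH^2(X)$, and
consider
$$
\coprod_i A \to \CH_{X/k}, \qquad (i, a) \mapsto \gamma_i + u(a).
$$
This map is injective. The index $i$ is detected at closed points, because every
covering of $\Spec k$ has a section and so $\CH_{X/k}(k) = CH^2(X)$. It is also
surjective. By Proposition \ref{lift}, every section of the target locally comes
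from a class over a smooth connected base, and such a class is the sum of some
$\gamma_i$ and a family. Hence $\CH_{X/k}$ is a smooth group scheme with
identity component $A$ and component group $CH^2(X)/A^2(X)$.

\subsection{Arbitrary fields.}

Let $k$ be arbitrary, and let $G$ be the group scheme just constructed for
$X_{\bar k}$. The field $\bar k$ is a filtered union of finite extensions of
$k$, each of which is an fppf covering. So $\CH_{X/k}$ satisfies descent along
$\bar k/k$, and it suffices to show that the resulting descent datum on $G$ is
effective.

Every point of $G(\bar k)$ is defined over a finite extension of $k$. Hence the
orbits of $\mathrm{Aut}(\bar k/k)$ on the components of $G$ are finite. The
union of the components in one orbit is a projective scheme, stable under the
descent datum. Together with that datum it is defined over a finite extension of
$k$. Descent of projective schemes along a finite field extension is effective.
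Thus $\CH_{X/k}$ is represented by a smooth group scheme, whose identity
component $A_0$ is an abelian variety with $(A_0)_{\bar k} = Ab^2(X_{\bar k})$.

Finally, $\Theta$ is determined by the canonical formula \eqref{inc}, so it is
invariant under $\mathrm{Aut}(\bar k/k)$. The scheme of homomorphisms
$A_0 \to A_0^\vee$ is \'etale over $k$, and hence $\Theta$ is defined over $k$.
It is a principal polarization because it is one over $\bar k$. $\square$

\begin{thebibliography}{GHS}

\bibitem[Ab]{Ab} S. Abhyankar, \textit{Resolution of singularities of embedded
algebraic surfaces}, Academic Press, 1966.

\bibitem[ACV]{ACV} J. Achter, S. Casalaina-Martin, C. Vial, Decomposition of the
diagonal, intermediate Jacobians, and universal codimension-2 cycles in positive
characteristic, arXiv:2007.07470.

\bibitem[Ba]{Ba} V. Baranovsky, Uhlenbeck compactification as a functor, Int.
Math. Res. Not. (2015).

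\bibitem[Be]{Be} A. Beauville, Vari\'et\'es de Prym et jacobiennes
interm\'ediaires, Ann. Sci. \'ENS 10 (1977).

\bibitem[BW1]{BW1} O. Benoist, O. Wittenberg, The Clemens--Griffiths method over
non-closed fields, Algebr. Geom. 7 (2020), 696--721.

\bibitem[BW2]{BW2} O. Benoist, O. Wittenberg, Intermediate Jacobians and
rationality over arbitrary fields, Ann. Sci. \'ENS 56 (2023), 1029--1084.

\bibitem[Bl]{Bl} S. Bloch, Cycles and biextensions, Contemp. Math. 83 (1989).

\bibitem[BK]{BK} S. Bloch, K. Kato, $p$-adic \'etale cohomology, Publ. Math.
IH\'ES 63 (1986).

\bibitem[BS]{BS} S. Bloch, V. Srinivas, Remarks on correspondences and algebraic
cycles, Amer. J. Math. 105 (1983).

\bibitem[Ci]{Ci} T. Ciurca, Prym varieties and cubic threefolds over $\ZZ$,
arXiv:2409.15580.

\bibitem[CP]{CP} V. Cossart, O. Piltant, Resolution of singularities of
threefolds in positive characteristic I, J. Algebra 320 (2008).

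\bibitem[De1]{De1} P. Deligne, Le d\'eterminant de la cohomologie, Contemp.
Math. 67 (1987).

\bibitem[De2]{De2} P. Deligne, Cohomologie des intersections compl\`etes, SGA 7
II, Expos\'e XI.

\bibitem[Fu]{Fu} W. Fulton, \textit{Intersection theory}, 2nd ed., Springer,
1998.

\bibitem[GL]{GL} T. Geisser, M. Levine, The $K$-theory of fields in
characteristic $p$, Invent. Math. 139 (2000).

\bibitem[Gi]{Gi} H. Gillet, Riemann--Roch theorems for higher algebraic
$K$-theory, Adv. Math. 40 (1981).

\bibitem[GHS]{GHS} T. Graber, J. Harris, J. Starr, Families of rationally
connected varieties, J. Amer. Math. Soc. 16 (2003).

\bibitem[GG]{GG} M. Green, P. Griffiths, \textit{On the tangent space to the
space of algebraic cycles on a smooth algebraic variety}, Ann. of Math. Studies
157, 2005.

\bibitem[Gr]{Gr} M. Gros, Classes de Chern et classes de cycles en cohomologie
de Hodge--Witt logarithmique, M\'em. Soc. Math. France 21 (1985).

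\bibitem[GS]{GS} M. Gros, N. Suwa, La conjecture de Gersten pour les faisceaux
de Hodge--Witt logarithmique, Duke Math. J. 57 (1988).

\bibitem[Il]{Il} L. Illusie, Complexe de de Rham--Witt et cohomologie
cristalline, Ann. Sci. \'ENS 12 (1979).

\bibitem[Ka]{Ka} B. Kahn, On the universal regular homomorphism in codimension
2, Ann. Inst. Fourier 71 (2021).

\bibitem[vdK]{vdK} W. van der Kallen, Le $K_2$ des nombres duaux, C. R. Acad.
Sci. Paris 273 (1971).

\bibitem[KM]{KM} N. Katz, W. Messing, Some consequences of the Riemann
hypothesis for varieties over finite fields, Invent. Math. 23 (1974).

\bibitem[Ko]{Ko} J. Koll\'ar, \textit{Rational curves on algebraic varieties},
Springer, 1996.

\bibitem[KT]{KT} J. Koll\'ar, Z. Tian, Stable maps of curves and algebraic
equivalence of 1-cycles, arXiv:2302.07069.

\bibitem[Le]{Le} F. Lecomte, Rigidit\'e des groupes de Chow, Duke Math. J. 53
(1986).

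\bibitem[Mu]{Mu} J. Murre, Applications of algebraic $K$-theory to the theory of
algebraic cycles, Lecture Notes in Math. 1124 (1985).

\bibitem[Ny]{Ny} N. Nygaard, Slopes of powers of Frobenius on crystalline
cohomology, Ann. Sci. \'ENS 14 (1981).

\bibitem[OP]{OP} M. Ojanguren, I. Panin, A purity theorem for the Witt group,
Ann. Sci. \'ENS 32 (1999).

\bibitem[SK]{SK} T. Shioda, T. Katsura, On Fermat varieties, T\^ohoku Math. J.
31 (1979).

\bibitem[TT]{TT} R. Thomason, T. Trobaugh, Higher algebraic $K$-theory of
schemes and of derived categories, The Grothendieck Festschrift III,
Birkh\"auser, 1990.

\bibitem[Vo]{Vo} C. Voisin, On the coniveau of rationally connected threefolds,
Geom. Topol. 26 (2022).

\bibitem[We]{We} C. Weibel, \textit{The $K$-book}, Amer. Math. Soc., 2013.

\end{thebibliography}

\end{document}
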